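\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vk}{\varkappa}
\newcommand{\vt}{\vartheta}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blow-up for unforced SQG]{Finite-time blow-up of classical solutions to the unforced SQG equation}
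\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that classical solutions of the inviscid Surface Quasi-Geostrophic (SQG) equation on $\R^2$ can break down in finite time. There is no forcing and no boundary. The initial datum is compactly supported and belongs to $C^{1,\gamma}$ for some $\gamma>0$, a class in which the equation is locally well posed. The solution consists of infinitely many disjoint monotone fronts. Each front carries a small dispersive wave, whose critical layer sharpens the next front and then partly widens it again. This excursion allows a very weak perturbation to excite the next wave.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Preliminaries and main result}
The SQG equation on $\R^2$ is
\begin{equation}\label{eq:SQG}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{1/2}.
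\end{equation}
It is the endpoint $\beta=1$ of the family $u=-\nabla^\perp\Lambda^{\beta-2}\theta$. For $\beta<1$, Bagnara, Galeati and Maurelli \cite{BGM} obtained global well-posedness by adding a rough transport noise. Their motivation is the lack of a global deterministic theory, and a basic question behind it is whether classical solutions really cease to exist. For \eqref{eq:SQG} the question goes back to Constantin, Majda and Tabak \cite{CMT}.

If $\gamma\in(0,1)$ and $\theta_0\in C^{1,\gamma}\cap L^2$, then \eqref{eq:SQG} has a unique local solution in the same class \cite{Wu}. We show that this solution need not be global.

\begin{theorem}\label{thm:main}
There exist $\gamma\in(0,1)$, $T_*\in(0,\infty)$ and a compactly supported $\theta_0\in C^{1,\gamma}(\R^2)$, smooth outside one point, with the following property. The solution of \eqref{eq:SQG} with datum $\theta_0$ belongs to $C([0,T];C^{1,\gamma})$ for every $T<T_*$, and
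\[
\lim_{t\uparrow T_*}\|\nabla\theta(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

\begin{remark}
The solution is bounded, compactly supported and of finite energy. By scaling, $\theta_0$ can be taken arbitrarily small in $C^{1,\gamma}$. The exponent $\gamma$ is small and we do not compute it. The proof does not give blow-up from $C^\infty$ data.
\end{remark}

\subsection{Main ideas of the proof}
Consider a monotone front $G\Theta(y)$ of unit width and large height $G$. It carries a wave of unit wavelength whose speed equals that of the fluid at some height $y_c$ outside the front. If the wave has amplitude $\eta$, particles near $y_c$ move like pendulums of frequency $\sigma=G\sqrt\eta$; these are Kelvin's cat's eyes. We take $\eta=G^{-1.3}$. The wave is then almost linear, since $G\eta\ll1$. Nevertheless it stretches material lines by any given power of $G$ in a time of order $\sigma^{-1}\log G\ll1$. This can turn a much smaller and almost flat front into a much steeper one, and we want to iterate.

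The obstacle is that the new front needs a wave of its own, which cannot be put in the initial datum. Indeed, undoing a compression by a factor larger than $G$ raises the tangential gradient from $G\eta$ to more than $\sigma^2\gg1$. Our main idea is to \emph{overshoot}. The new front is first made thinner than necessary, by a factor $\lambda\approx G^{100}$. In that state a transversal wave of size about $\eta/\lambda$ displaces it by $\eta$ times its width. The excess compression is then undone, and the displacement becomes the required wave. Both the front and the transversal wave start with tiny gradients.

The iteration therefore needs a particle whose neighbourhood is stretched and then unstretched. We find it at a tangency between the separatrices of two successive pendulums.

Finally, H\"older regularity requires the length scales to be powers of $G$, so we cannot afford Gr\"onwall factors such as $e^G$. Monotone fronts are stable, and a weighted energy estimate reduces all losses to powers of $G$.

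\subsection{Review of existing literature}
\emph{Singularities for SQG.} C\'ordoba \cite{Cor} excluded the simple hyperbolic scenario of \cite{CMT}. A cascade of filament instabilities was observed numerically in \cite{SD}. Blow-up is known for solutions of infinite energy \cite{CC}, and for patches of less singular models in a half-plane \cite{KRYZ,GP}. He and Kiselev \cite{HK} constructed solutions which either blow up or grow exponentially. The ill-posedness results of \cite{CM1,JK} concern instantaneous loss of regularity in spaces such as $C^k$ and $H^2$. We are not aware of an earlier example of blow-up for \eqref{eq:SQG}, with finite energy and no force, in a class where it is locally well posed.

\emph{Regularization by noise.} The results of \cite{BGM} were refined in \cite{BG}. For SQG itself, pathwise uniqueness of $L^p$-valued solutions under a sufficiently rough Kraichnan noise is proved in \cite{GLP}. Theorem \ref{thm:main} shows that the deterministic $C^{1,\gamma}$ theory cannot provide a global counterpart of these results.

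\emph{Related methods.} For the $3$D Euler equations, $C^{1,\gamma}$ blow-up is due to Elgindi \cite{Elg}. The strategy of building a singularity from infinitely many layers, each amplified by the previous ones, comes from C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} and from \cite{CM2}. Multiscale cascades also underlie the recent non-uniqueness theorems for unforced $2$D Euler \cite{Cho,Coi,HQSZ}. For the dynamics of thin SQG fronts and their logarithmic dispersion see \cite{FR,HS}. Our weight is a version of Rayleigh's, as used for instance in \cite{MW}. The touching separatrices are those of Chirikov's overlap criterion \cite{Chi}.

\subsection{Structure of the paper}
Section \ref{sec:prelim} states the inductive step and deduces Theorem \ref{thm:main}. Section \ref{sec:front} constructs a front and its wave in an affine flow. Section \ref{sec:glue} inserts them into an exact solution, and Section \ref{sec:particle} finds the particle for the next step. Appendix \ref{app} contains three auxiliary lemmas.

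\subsection{Notation}
Multiplying $\theta$ by a constant, we assume from now on that
\[
u=R\theta:=\nabla^\perp\psi,\qquad \psi(z)=\frac12\int\frac{\theta(z')}{|z-z'|}\dd z',\qquad \nabla^\perp=(-\partial_2,\partial_1).
\]
We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Hats denote Fourier transforms in the first variable, $f=\int\hat f(k)e^{ikx}\dd k$.

Five large absolute constants are chosen in the order $N,M,C_*,b,G_0$. We work with $G\geq G_0$ and set
\[
S=G^{C_*/b},\qquad L=G^M,\qquad r=L^{-100}.
\]
We write $A\lesssim B$, or $A=O(B)$, if $|A|\leq C'(S\log G)^{C''}B$, where $C',C''$ do not depend on $G$ and $C''$ does not depend on $b$. Only finitely many such bounds are used. By the choice of $b$ and $G_0$, every hidden factor is therefore at most $G^{1/1000}$.

In expressions $G^C$ and $L^{-c}$, the positive exponents depend on neither $M$ nor $b$. A quantity is \emph{negligible} if it is $\lesssim G^CL^{-c}$. By the choice of $M$, it is then smaller than any of the powers $G^{-C}$ that we meet.

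\section{Preliminaries}\label{sec:prelim}

\subsection{The inductive step}
The large absolute constant $X_0$ below is fixed after Lemma \ref{lem:mode}.

\begin{definition}
A function $X:[0,T]\to(0,\infty)$ is an \emph{$(S,G)$-profile} if there are times $0<t_0<t_1<t_b<t_2<t_*\leq T-1/S$ such that:
\begin{itemize}
\item[(P1)] $G^{-4}\leq X\leq G^{-2}$ on $[0,t_0]$, $X(t_1)=G^{50}$, and $\lambda:=X(t_b)\in[G^{99},G^{101}]$;
\item[(P2)] $X(t)\leq SX(t')$ whenever $t'$ lies between $t$ and $t_b$;
\item[(P3)] $X\geq1.05X_0$ on $[t_1,t_2]$, $0.9X_0\leq X\leq1.2X_0$ on $[t_2,T]$, $X(t_*)=X_0$ and $X'(t_*)=0$.
\end{itemize}
\end{definition}

\begin{definition}
A smooth compactly supported solution $\theta$ on $[0,T]$, $T\leq1$, with flow $\Xi_t$, is \emph{$(S,G)$-admissible} if the following hold on $[0,T]$.
\begin{itemize}
\item[(A1)] $\|\theta(t)\|_{H^N}\leq S$, and $|\nabla\Xi_t|\leq S$ on $\supp\nabla\theta(0)$.
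\item[(A2)] There is a Lipschitz weight $\mu(t,z)\in[1/S,1]$, with $|\nabla\mu|\leq S$, such that for all $f\in L^2$
\[
\cQ(f):=\int(\partial_t\mu+u\cdot\nabla\mu)f^2-2\int\mu f\,Rf\cdot\nabla\theta\leq\log S\int\mu f^2 .
\]
\item[(A3)] There is a trajectory $z_*(t)=\Xi_t(z_*(0))$ such that $\nabla\theta=0$ and $\mu=1$ on $B(z_*(t),1/S)$. For some vector $e_0$, the function $X(t)=|\nabla\Xi_t(z_*(0))e_0|$ is an $(S,G)$-profile.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:step}
For $G\geq G_0$ there exists a $(G^{C_*},G^b)$-admissible solution. Moreover, if $\theta$ is $(S,G)$-admissible on $[0,T]$, there is a $(G^{C_*},G^b)$-admissible solution $\theta^+$ on $[0,T^+]$ such that:
\begin{itemize}
\item[i)] $t_*-G^{-1/4}\leq t_0^+$ and $t_*<t_*^+<T^+\leq t_*+G^{-1/4}\leq T$;
\item[ii)] $\|\theta^+-\theta\|_{L^\infty}\leq2rG$ on $[0,T^+]$, and $\|\nabla(\theta^+-\theta)\|_{L^\infty}\leq G^{-1/2}$ on $[0,t_0]$;
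\item[iii)] $B(z_*(0),1/G)$ contains $z_*^+(0)$ and $\supp(\theta^+-\theta)(0)$;
\item[iv)] for each $t\in[t_*,T^+]$ there are two points at distance at most $r$ where the values of $\theta^+(t)$ differ by at least $rG/2$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G_{n+1}=G_n^b$ and $r_n=G_n^{-100M}$. Theorem \ref{thm:step} gives $(G_n^{C_*},G_{n+1})$-admissible solutions $\theta^n$ with $\theta^{n+1}=(\theta^n)^+$. By i), $t_*^n\uparrow T_*$, $T^n\downarrow T_*$ and $t_0^n\to T_*$ for some $T_*>0$. By ii), $\theta^n$ converges uniformly on $[0,T_*]\times\R^2$ to a continuous function $\theta$.

Interpolating ii) with (A1), for small $\gamma>0$ we get $\|\theta^{n+1}-\theta^n\|_{C^{1,\gamma}}\leq G_{n+1}^{-1/4}$ on $[0,t_0^n]$. The convergence thus holds in $C([0,T];C^{1,\gamma})$ for every $T<T_*$. By iii), $\theta(0)$ is compactly supported and smooth outside $\lim z_*^n(0)$. The $L^1$ norms are conserved and hence bounded, so the velocities converge as well and $\theta$ is the classical solution.

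Since $\sum_{m>n}2r_mG_m\leq r_n$, iv) shows that $\theta(T_*)$ has a difference quotient at least $G_n/2-2$ for every $n\geq1$. So $\theta(T_*)$ is not Lipschitz, and the claim follows by lower semicontinuity of the Lipschitz seminorm.
\end{proof}

\subsection{Coordinates along the trajectory}
Let $\theta$ be $(S,G)$-admissible and $D(t)=\nabla u(t,z_*(t))$, so that $|D|+|D'|\lesssim1$. Write $\nabla\Xi_t(z_*(0))e_0=Xe$ with $|e|=1$, and set $E(t)(x,y)=xXe+yX^{-1}e^\perp$. Then $\det E=1$ and
\[
E^{-1}(DE-E')(x,y)=(gy,0),\qquad g=X^{-2}(e\cdot De^\perp+e^\perp\cdot De).
\]
In the coordinates $z=z_*+rE(x,y)$, the affine part of $u$ is therefore the shear $(gy,0)$. With $\kappa:=X^{-2}$ we have
\begin{equation}\label{eq:bg}
|X'|+|X''|\lesssim X,\qquad |g|+|g'|\lesssim\kappa,\qquad G^{-4}\lesssim X\lesssim\lambda .
\end{equation}
In the same coordinates, a scalar $rf(x,y)$ induces the velocity $R_tf=\nabla^\perp\psi_f$, where
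\begin{equation}\label{eq:Rt}
\psi_f=\frac{\mathsf k*f}{2X},\quad \mathsf k(x,y)=(x^2+\kappa^2y^2)^{-1/2},\quad
\hat\psi_f(k,y)=\frac1X\int K_0(\kappa|k||y-y'|)\hat f(k,y')\dd y' .
\end{equation}
Also $R_t=(X^{-1}R^1,XR^2)$, where $R^1,R^2$ are skew-adjoint on $L^2$ with norm $\pi$. The Bessel function $K_0$ is positive and decays exponentially. It satisfies $|K_0(z)-\log(2/z)+\gamma_E|\leq Cz$, where $\gamma_E$ is Euler's constant, and
\begin{equation}\label{eq:K0}
\int K_0(\vk|y|)e^{-iqy}\dd y=\frac{\pi}{\sqrt{\vk^2+q^2}},\qquad
|\partial_y^{j+1}K_0(\vk y)|+\vk|\partial_y^jK_0(\vk y)|\leq\frac{C^{j+1}j!}{y^{j+1}}
\end{equation}
for $j\geq0$ and $y>0$.

The first assertion of Theorem \ref{thm:step} is proved along with the second. For it, take $\theta=0$, $\mu=1$, $X\equiv X_0$, $g=0$, $t_1=t_2=0$, $t_*=1/2$ and $T=1$, and put $\vt\equiv0$ and $h\equiv1$ in Section \ref{sec:front}. The wave is then present in the initial datum, and all estimates involving $\vt$ or the interval $[0,t_1]$ are omitted.

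\section{A front in an affine flow}\label{sec:front}

Fix a smooth $\Theta$, equal to $-1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, with $\Theta'$ even and nonnegative. Put
\[
U(y)=\int\log|y-s|\,\Theta'(s)\dd s,\qquad \bar U(t,y)=gy+\frac GXU(y).
\]
By \eqref{eq:Rt}, the front $G\Theta(y)$ induces the velocity $(GU/X,0)$, up to a divergent constant which we restore in Section \ref{sec:glue}. The aim of this section is to solve, up to a negligible error,
\begin{equation}\label{eq:model}
\partial_tw+\big((\bar U,0)+R_tw\big)\cdot\nabla(G\Theta(y)+w)=0 .
\end{equation}

\subsection{The equations}
We look for $w=w_f+\vt$. The function $\vt$ is supported in $G^{90}\leq|y|\leq2G^{210}$. The function $w_f$ equals $G\Theta(s)-G\Theta(y)$, where $s(t,x,y)$ is defined by $y=s+\zeta(t,x,s)$ for $|s|\leq2$, and it vanishes elsewhere. Thus
\begin{equation}\label{eq:psif}
\psi_{w_f}(x,y)=-\frac G{2X}\iint\Theta'(s')\int_0^{\zeta(x-x',s')}\mathsf k(x',y-s'-y')\dd y'\dd x'\dd s' .
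\end{equation}
The curves $s=\mathrm{const}$ move with the fluid if and only if $\zeta_t=\partial_x[\psi(x,s+\zeta)]$, where $\psi$ is the total stream function. We insert \eqref{eq:psif} and use $\int(\mathsf k(x,y)-\mathsf k(x,y'))\dd x=2\log|y'/y|$. This shows that \eqref{eq:model} follows from
\begin{align}
\partial_t\hat\zeta+ik\Big(\frac GX\cL_{\kappa|k|}+gs\Big)\hat\zeta&=ik\big[\cN(\zeta)+\psi_\vt(x,s+\zeta)\big]^\wedge,\label{eq:zeta}\\
\partial_t\vt+\bar U\partial_x\vt&=-R_tw\cdot\nabla\vt .\label{eq:vt}
\end{align}
Here, with $\Delta\zeta=\zeta(x,s)-\zeta(x-x',s')$,
\begin{align*}
\cL_\vk f(s)&=U(s)f(s)+\int K_0(\vk|s-s'|)f(s')\Theta'(s')\dd s',\\
\cN(\zeta)&=-\frac{g\zeta^2}2+\frac G{2X}\iint\Theta'(s')\int_0^{\Delta\zeta}\big[\mathsf k(x',s-s'+y')-\mathsf k(x',s-s')\big]\dd y'\dd x'\dd s' .
\end{align*}
The operator $\cL_\vk$ is self-adjoint on $L^2_\Theta:=L^2(\Theta'\dd s)$. In this section $C^j$ means $C^j([-2,2])$ unless stated otherwise.

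\begin{lemma}\label{lem:mode}
For $\vk\leq\vk_0$, the operator $\cL_\vk$ has a simple eigenvalue $c(\vk)$ with a real even eigenfunction $\phi_\vk$, normalised in $L^2_\Theta$, such that
\[
|(\vk\partial_\vk)^n(c(\vk)-\log(2/\vk)+\gamma_E)|+\|(\vk\partial_\vk)^n(\phi_\vk-1)\|_{C^j}\leq C_{n,j}\vk .
\]
The inverse of $\cL_\vk-c(\vk)$ on $\phi_\vk^\perp$, and the inverse of $\cL_\vk-c'$ for $1/2\leq|c'-c(\vk)|\leq1$, are uniformly bounded on each $C^j$.
\end{lemma}
\begin{proof}
Let $\Pi f=\int f\Theta'$ and $\mathcal Bf(s)=\int\log|s-s'|(f(s)-f(s'))\Theta'(s')\dd s'$. Then $\Pi$ projects onto the constants and $\Pi\mathcal B=\mathcal B\Pi=0$. The operator $\cL_\vk-(\log(2/\vk)-\gamma_E)\Pi-\mathcal B$ has norm at most $C\vk$ on $C^j$, and so do its derivatives in $\log\vk$. For small $\vk_0$ the logarithm is much larger than the norm of $\mathcal B$ on $C^0$. The statements in $C^0$ then follow from Neumann series and the Riesz projection. They pass to $C^j$, because $U-c'$ stays away from zero and convolution with $K_0$ gains half a derivative in H\"older spaces. Evenness follows from simplicity.
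\end{proof}

Fix $X_0$ so large that $\kappa_0=X_0^{-2}$ satisfies $10\kappa_0\leq\vk_0$ and $C_{n,0}\kappa_0\leq10^{-4}$ for $n=0,1$. Define $y_c$ by $U(y_c)=c(\kappa_0)$ and $y_c>1$. We may assume $X_0,y_c\geq10$.

\subsection{Estimates for the operators}
For $f$ with values in a space $Y$ of functions of $s$ or $y$, let
\[
\|f\|_Y=\big\|\langle k\rangle^m\|\hat f(k)\|_Y\big\|_{L^1_k}+G^{-1}\big\|\langle k\rangle^m\|\hat f(k)\|_Y\big\|_{L^2_k}.
\]
These norms satisfy the usual product estimates, by Young's inequality. For $\vt$ we use, at each time,
\[
\tn\vt=\sum_{j\leq m}\omega^{-j}\|\partial_y^j\vt\|_{L^\infty},\qquad \omega(t)=\kappa+G^{-85}.
\]
An inequality between such norms means that for each $m$ on the left it holds with some larger $m$ on the right. We apply these inequalities a number of times which depends only on $M$, so the loss of derivatives is harmless. Set $\Gamma=G^9$ on $[0,t_1]$ and $\Gamma=G$ on $(t_1,T]$. Then $G/X+|g|\lesssim\Gamma$.

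\begin{lemma}\label{lem:linear}
Let $\zeta(t_1)=0$, and let the left side of \eqref{eq:zeta} equal $\hat F$. Taking suprema over either of the two time intervals, for $j\geq1$,
\[
\|\zeta\|_{L^2_\Theta}\lesssim\|F\|_{L^2_\Theta},\qquad
\|\zeta\|_{C^0}\lesssim\|F\|_{C^0}+\Gamma\|F\|_{L^2_\Theta},\qquad
\|\zeta\|_{C^j}\lesssim\|F\|_{C^j}+\Gamma\|\zeta\|_{C^{j-1}}.
\]
If $\partial_t\vt+\bar U\partial_x\vt=F$ and all supports lie in $|y|\geq G^{90}$, then $\sup_t\tn\vt\lesssim\tn{\vt(t_b)}+\sup_t\tn F$.
\end{lemma}
\begin{proof}
The first bound follows from self-adjointness. For the other two, integrate the multiplication part $ik\bar U(t,s)$ exactly and regard the convolution as a source. This source is at most $C\Gamma|k|(1+|\log\kappa|k||)\|\hat\zeta\|_{L^2_\Theta}$, up to hidden factors, which gives the second bound.

For the third, $\partial_sK_0(\vk|s|)$ is odd and bounded by $C/|s|$. The $j$-th derivative of the convolution is therefore at most $C\log(1/\epsilon)\|\hat\zeta\|_{C^{j-1}}+C\epsilon\|\hat\zeta\|_{C^j}$. Take $\epsilon=G^{-20}\langle k\rangle^{-1}$ and apply Gr\"onwall's lemma.

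Finally, let $t'$ lie between $t_b$ and $t$. By (P2) and \eqref{eq:bg}, $\omega(t')\lesssim\omega(t)$ and $|\partial_y^j\int_{t'}^t\bar U|\lesssim\omega(t)^j$ on $|y|\geq G^{90}$. Duhamel's formula gives the last claim.
\end{proof}

\begin{lemma}\label{lem:nonlinear}
Suppose that $\|\zeta\|_{C^0}\lesssim a\leq G^{-1}$ and $\kappa\|\zeta\|_{C^0}+\|\zeta\|_{C^1}\lesssim G^{-0.1}$, and likewise for $\tilde\zeta$. For $Y\in\{C^0,L^2_\Theta\}$ and $j\geq2$,
\begin{gather*}
\|\cN(\zeta)-\cN(\tilde\zeta)\|_Y\lesssim\Gamma a^{0.99}\|\zeta-\tilde\zeta\|_Y,\qquad
\|\cN(\zeta)\|_{C^1}\lesssim\Gamma a^{0.99}\|\zeta\|_{C^1},\\
\|\cN(\zeta)\|_{C^j}\lesssim\Gamma a^{0.99}\|\zeta\|_{C^j}+(G+\|\zeta\|_{C^{j-1}})^{C}(1+\|\zeta\|_{C^j})^{1/2}.
\end{gather*}
\end{lemma}
\begin{proof}
The term $g\zeta^2$ is immediate. Put $\varrho=(x'^2+\kappa^2(s-s')^2)^{1/2}$. The Legendre expansion reads
\begin{equation}\label{eq:legendre}
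\mathsf k(x',s-s'+\Delta\zeta)-\mathsf k(x',s-s')=\frac1\varrho\sum_{n\geq1}P_n\Big(\frac{\kappa(s'-s)}\varrho\Big)\Big(\frac{\kappa\Delta\zeta}\varrho\Big)^n,\qquad |P_n|\leq1 .
\end{equation}
For each $k$,
\begin{equation}\label{eq:twobounds}
\frac{\kappa|\widehat{\Delta\zeta}|}\varrho\leq\min\Big\{\kappa|k|\sup|\hat\zeta|+\sup|\partial_s\hat\zeta|,\ \frac{2\kappa}\varrho\sup|\hat\zeta|\Big\}.
\end{equation}
By the first bound, the series converges in our norm with $Y=L^\infty(\mathrm dx'\mathrm ds\,\mathrm ds')$. On one factor we interpolate the two bounds. It follows that \eqref{eq:legendre} equals $\varrho^{-1}(\kappa a/\varrho)^{0.99}$ times a function of norm $\lesssim1$. Moreover
\[
\int\varrho^{-1}(\kappa a/\varrho)^{0.99}\dd x'=C(a/|s-s'|)^{0.99}.
\]
The derivative of $\cN$ in a direction $f$ is the integral of $\Delta f$ against \eqref{eq:legendre}. Schur's test now gives the first claim.

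To differentiate in $s$, keep $s-s'$ fixed, so that derivatives fall only on $\Theta'$ and $\Delta\zeta$. Terms in which at most one factor $\Delta\partial_s^{i}\zeta$ appears are estimated as above. The remaining terms contain $n\geq2$ factors $\Delta\partial_s^{j_i}\zeta$, with $j_i\geq1$ and $\sum j_i\leq j$, and a kernel of size $\kappa^{n-1}\varrho^{-n}$. Bound one factor by its supremum, one by the interpolated form of \eqref{eq:twobounds}, and the others by the first bound in \eqref{eq:twobounds}. The $C^j$ norm then appears at most to the power $0.01$.
\end{proof}

We also need the interaction between the two parts of $w$. From \eqref{eq:Rt} and \eqref{eq:K0}, using the oddness of $\partial_yK_0$ on $|y-y'|\leq1/\omega$,
\begin{equation}\label{eq:int1}
\tn{(R_t\vt)_1}\lesssim X^{-1}\tn\vt,\qquad \tn{(R_t\vt)_2}\lesssim X\tn\vt .
\end{equation}
Near the front the kernel is smooth, and $\|\partial_y^j\psi_\vt\|_{C^0}\lesssim C^jj!X^{-1}\tn\vt$ for $j\geq1$. Expanding in powers of $\zeta$ gives
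\begin{equation}\label{eq:int2}
\|\psi_\vt(x,s+\zeta)-\psi_\vt(x,s+\tilde\zeta)\|_Y\lesssim X^{-1}\tn\vt\,\|\zeta-\tilde\zeta\|_Y,\qquad Y\in\{C^0,L^2_\Theta\},
\end{equation}
and $s$-derivatives are bounded by the chain rule. Expanding \eqref{eq:psif} in the same way, for $|y|\geq2$ we get
\begin{equation}\label{eq:int3}
\|\partial_y^j(R_tw_f)_1(\cdot,y)\|\lesssim\frac{G\|\zeta\|_{C^0}}{X|y|^{1+j}},\qquad
\|\partial_y^j(R_tw_f)_2(\cdot,y)\|\lesssim\frac{G\|\zeta\|_{C^0}}{X|y|^{j}}\min\Big\{1,\frac{X^2}{|y|}\Big\}.
\end{equation}
The same bounds hold for differences. For the part which is linear in $\zeta$ one may replace $\|\zeta\|_{C^0}$ by $\|\zeta\|_{L^2_\Theta}$, and for the rest by $\|\zeta\|_{C^0}^2$.

\subsection{The wave}
Set
\[
\eta=G^{-1.3},\qquad\sigma=G^{0.35},\qquad\ell=G^{0.65},\qquad\tau_-=103\,b\log G,\qquad\tau_+=100\,b\log G .
\]
The construction depends on a parameter $V\in[3,5]$. Choose a smooth function $P(\tau)$, supported in $[-\tau_--2,\tau_++2]$, such that $|P|\leq1$, all derivatives in $(\tau,V)$ are $\lesssim1$, and
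\begin{equation}\label{eq:P}
P=1\ \text{ on }[-\tau_--1,0],\qquad P=e^{-iV\tau}\ \text{ on }[1/\log G,\tau_++1].
\end{equation}
Let $\Psi(\vk,y)=\int K_0(\vk|y-s|)\phi_\vk(s)\Theta'(s)\dd s$ and $\nu=-\kappa_0c'(\kappa_0)/X_0>0$. Define the envelope $A$ by
\[
A(\nu\tau)=\frac{X_0^2\,P(\tau)}{2U'(y_c)\Psi(\kappa_0,y_c)} .
\]
We specify Fourier transforms for $k>0$ and extend them so that the functions are real. For $t\geq t_1$ let
\begin{gather}
\Phi(t,k)=k\int_{t_*}^t\frac GXc(\kappa k)\dd t',\qquad
a(t,k)=\eta\ell\hat A(\ell(k-1))\,\chi(G^{0.6}(k-1))\,e^{-i\Phi(t,k)},\notag\\
\psi_1(t,x,y)=-\frac{2G}Xh(t)\Re\int_0^\infty a(t,k)\Psi(\kappa k,y)e^{ikx}\dd k .\label{eq:psi1}
\end{gather}
The function $h$ describes how the wave is switched on. It vanishes for $t<t_1$, and afterwards
\[
h(t)=\frac1J\int_{t_1}^tq,\qquad J=\int_{t_1}^{t_*}q,\qquad q=\frac X{\sqrt{1+X^4\Sigma^2}},\qquad\Sigma(t)=\int_{t_b}^tg .
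\]
By \eqref{eq:bg}, $q\geq\lambda/4$ on an interval of length $\gtrsim1$ around $t_b$. Hence $J\gtrsim\lambda$, $h'\lesssim X/\lambda\lesssim1$, and $|h-1|\lesssim1/\lambda$ on $[t_2,T]$.

\begin{lemma}\label{lem:ansatz}
There are $\zeta_0,\vt_0$ such that $\zeta_0=0$ for $t<t_1$, $\partial_t\vt_0+\bar U\partial_x\vt_0=0$ and $\tn{\vt_0}\lesssim\eta/\lambda$. For $t\geq t_1$, the function $\zeta_0$ differs by $O(\eta/G)$ in every $C^j$ from the one with transform $ha\phi_{\kappa k}$. The pair solves \eqref{eq:zeta} up to an error which, in every $C^j$, is $O(G^{-50})$ on $[0,t_1]$ and $O(G^{-2.2})$ on $[t_1,T]$.
\end{lemma}
\begin{proof}
\emph{Step 1: the transversal wave.} Let
\[
\hat\vt_0(t,k,y)=\frac{a(t_b,k)}{i\pi J}\big[\chi(y/G^{210})-\chi(y/G^{90})\big]\exp\Big(-ik\int_{t_b}^t\bar U(t',y)\dd t'\Big).
\]
Its bound follows from Lemma \ref{lem:linear}. On $[0,t_1]$ we have $X\lesssim G^{50}$, and \eqref{eq:int1} gives the claim there. For $t\geq t_1$ and $|s|\leq2$ we claim that
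\begin{equation}\label{eq:imprint}
ik\hat\psi_{\vt_0}(k,s)=a(t_b,k)J^{-1}\big(q+O(G^{90})\big)=a(t_b,k)\big(h'+O(G^{-9})\big).
\end{equation}
Indeed, replace the bracket by $1$ and $\bar U$ by $gy$. Then \eqref{eq:K0} gives exactly $qe^{-ik\Sigma s}$, which is $q+O(1)$ because $\Sigma\lesssim\kappa$. The inner cutoff changes this by $O(G^{90}/X)$, and the outer one by an exponentially small amount. The omitted phase is $O(G/X)$ by (P2), so it contributes $O(G)$. The $s$-derivatives of the error are $O(1)$ by \eqref{eq:K0}.

\emph{Step 2: the linear terms.} Write $\phi=\phi_{\kappa k}$ and $c=c(\kappa k)$. The function $\partial_t\phi+ikgs\phi$ is $O(\kappa)$. It is orthogonal to $\phi$, by normalisation and parity. Define
\[
\phi_1=-\frac X{ikG}(\cL_{\kappa k}-c)^{-1}(\partial_t\phi+ikgs\phi),\qquad\text{so that}\quad\phi_1,\ \partial_t\phi_1=O\Big(\frac1{XG}\Big).
\]
The left side of \eqref{eq:zeta}, applied to $ha(\phi+\phi_1)$, equals
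\[
h'a(\phi+\phi_1)+ha(\partial_t\phi_1+ikgs\phi_1)=h'a(t_b,k)+O(|a|/G).
\]
Here we used $h'\lesssim X/\lambda$ and $|a(t,k)-a(t_b,k)|\lesssim|a|G/X$. This matches \eqref{eq:imprint} up to an error $O(\eta/G)$. By \eqref{eq:int2}, evaluating $\psi_{\vt_0}$ at $s+\zeta_0$ causes a smaller error.

\emph{Step 3: the quadratic terms.} By \eqref{eq:legendre}, the quadratic part of $\cN+g\zeta^2/2$ is
\[
-\frac G{4X}\iint\Theta'(s')\kappa^2(s-s')\varrho^{-3}(\Delta\zeta)^2\dd x'\dd s' .
\]
Evaluate the associated symmetric bilinear form on $\phi_{\kappa|k_1|}e^{ik_1x}$ and $\phi_{\kappa|k_2|}e^{ik_2x}$, and write the result as $(G/X)Be^{i(k_1+k_2)x}$. For these functions $|\Delta\zeta|\lesssim\min\{1,|x'|+|s-s'|\}$. Hence $B$ and $\partial_tB$ are $O(1)$ in every $C^j$.

If $k_1k_2<0$, then $|k_1+k_2|\leq4G^{-0.6}$ on the support of the amplitudes. Because of the factor $ik$ in \eqref{eq:zeta}, these interactions contribute $O(G^{0.4}\eta^2)=O(G^{-2.2})$.

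If $k_1,k_2>0$ and $k=k_1+k_2$, put $\bar c=(k_1c(\kappa k_1)+k_2c(\kappa k_2))/k$. Then $\bar c-c(\kappa k)$ is close to $\log2$. By Lemma \ref{lem:mode}, $\phi_2=(\cL_{\kappa k}-\bar c)^{-1}B$ and $\partial_t\phi_2$ are $O(1)$. Set
\[
\hat\zeta_0(k)=ha(k)(\phi+\phi_1)+h^2\int_0^ka(k_1)a(k-k_1)\phi_2\dd k_1 .
\]
The last term cancels these interactions up to $O(\eta^2)$. All other terms of $\cN(\zeta_0)$ are $O(\eta^2+G\eta^3)$ by \eqref{eq:legendre}.
\end{proof}

\subsection{Removal of the error}

\begin{proposition}\label{prop:core}
There are spatially smooth $\zeta,\vt$ on $[0,T]$ with the following properties.
\begin{itemize}
\item[a)] They solve \eqref{eq:zeta}--\eqref{eq:vt} up to errors which are negligible in $H^3$. The $H^j$ norms of $\zeta,\vt,w$ are $\lesssim G^{C_j}$. The maps $(t,V)\mapsto\zeta,\vt,R_tw\in L^2$ are Lipschitz with constant $\lesssim G^C$.
\item[b)] $|\zeta|+|\zeta_x|\lesssim G^{-40}$ on $[0,t_1]$ and $|\zeta|+|\zeta_x|\lesssim G^{-1.2}$ on $[t_1,T]$. Moreover $|\zeta_s|\lesssim G^{-0.2}$, $|\vt|+|\vt_x|\lesssim1/\lambda$ and $X|\vt_y|\lesssim G^{-85}$.
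\item[c)] For $|y|\geq G^{90}/2$, the velocity $(u_1,u_2)=(\bar U,0)+R_tw$ satisfies
\[
|\partial_xu_1|\leq1,\qquad|\partial_yu_1|\lesssim\omega,\qquad|u_2|+|\partial_xu_2|\lesssim\min\{1,XG^{-85}\}.
\]
\item[d)] In $C^1(\R\times[2,2y_c])$ we have $R_tw=O(G^{-30})$ on $[0,t_1]$, and $R_tw=\nabla^\perp\psi_1+O(G^{-1.2})$ on $[t_1,T]$.
\end{itemize}
\end{proposition}
\begin{proof}
Starting from Lemma \ref{lem:ansatz}, define $(\zeta_{i+1},\vt_{i+1})$ by \eqref{eq:zeta}--\eqref{eq:vt} with $(\zeta_i,\vt_i)$ on the right. Keep the values $\zeta_0(t_1)$ and $\vt_0(t_b)$ fixed. We show by induction that
\begin{equation}\label{eq:ind}
\|\zeta_i\|_{C^0}\lesssim\begin{cases}G^{-40},&t<t_1,\\G^{-1.2},&t\geq t_1,\end{cases}\qquad\|\zeta_i\|_{C^1}\lesssim G^{-0.2},\qquad\tn{\vt_i}\lesssim\eta/\lambda,
\end{equation}
and that $n_i\lesssim G^{-1.2-i/10}$, where
\[
n_i=\sup_t\big(\Gamma\|\zeta_{i+1}-\zeta_i\|_{L^2_\Theta}+\|\zeta_{i+1}-\zeta_i\|_{C^0}+G^{10}\lambda\tn{\vt_{i+1}-\vt_i}\big).
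\]
Since $X^{-1}+X\omega\lesssim\lambda G^{-85}$, the bounds \eqref{eq:int1} and \eqref{eq:int3} give
\[
\tn{R_t\tilde\vt\cdot\nabla\vt}\lesssim\lambda G^{-85}\tn{\tilde\vt}\,\tn\vt,\qquad
\tn{R_tw_f\cdot\nabla\vt}\lesssim G^{-80}\|\zeta\|_{C^0}\tn\vt,
\]
and likewise for differences. Together with Lemmas \ref{lem:linear} and \ref{lem:ansatz}, this yields $n_0\lesssim G^{-1.2}$.

Under \eqref{eq:ind}, the factor $\Gamma a^{0.99}$ of Lemma \ref{lem:nonlinear} is at most $G^{-0.18}$. By \eqref{eq:int1}, a change $\tilde\vt$ of $\vt$ changes the first two terms of $n_i$ by $O(\Gamma\lambda\tn{\tilde\vt})$. Using also \eqref{eq:int2} and the last display, we get $n_{i+1}\lesssim G^{-0.18}n_i$.

Summing the increments gives the bounds on $\vt_i$, and on $\|\zeta_i\|_{C^0}$ for $t\geq t_1$. For $t<t_1$ the right side of \eqref{eq:zeta} is $O(G^{-50})$, so $\|\zeta_{i+1}\|_{C^0}\lesssim G^{-41}$. The $C^1$ bound follows from Lemmas \ref{lem:linear} and \ref{lem:nonlinear}, applied to $\zeta_{i+1}-\zeta_0$. This closes the induction.

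The same lemmas propagate the bounds $\|\zeta_i\|_{C^j}\lesssim G^{C_j}$, if each $C_j$ is large enough in terms of $C_{j-1}$. Indeed, the top norm enters the right side only with a small factor or with the power $1/2$. In particular the exponents $C_j$ do not depend on $i$.

Stop after $10(M+300)$ steps. The errors are differences of consecutive right sides, so they are $O(1/L)$ in $L^2$ and negligible in $H^3$ by interpolation. The Lipschitz bound in $t$ follows from the equations. The one in $V$ follows by applying the difference estimates to the sequences for two values of $V$. This proves a).

Statements b) and c) follow from \eqref{eq:ind}, \eqref{eq:int1} and \eqref{eq:int3}. For d), note that $\psi_1$ is the linear part of \eqref{eq:psif} evaluated on $ha\phi$. The rest of $\zeta$ is $O(G^{-2.2})$ in $L^2_\Theta$, the nonlinear part of $R_tw_f$ is $O(G^{-1.4})$, and $R_t\vt=O(\eta)$.
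\end{proof}

\section{Gluing and stability}\label{sec:glue}

In this section we construct $\theta^+$ on $[0,T]$ for every $V\in[3,5]$. We verify (A1), (A2) and the estimates on $\theta^+$ in Theorem \ref{thm:step}.

\subsection{Localisation}
Consider the strips $iL^{10}\leq|x|\leq(i+1)L^{10}$ with $1\leq i\leq L$. By Proposition \ref{prop:core} a), on one of them the squared $L^2$ norm of $(\zeta,\vt,R_tw)$, integrated in $(t,V)$, is $\lesssim G^C/L$. Fix this $i$. The Lipschitz bounds and interpolation show that $\zeta,w,R_tw$ are negligible in $H^3$ on this strip, uniformly in $(t,V)$.

Let $\chi_1(x)\in[0,1]$ equal $1$ for $|x|\leq(i+\frac13)L^{10}$ and $0$ for $|x|\geq(i+\frac23)L^{10}$, and let it vary on the scale $L^{10}$. Set
\[
\theta_c=\chi_1(x)\big(G\Theta_L(y)+w\big),\qquad\Theta_L(y)=\Theta(y)\chi(y/L),\qquad\Omega=\{|x|\leq(i+1)L^{10},\ |y|\leq3L\}.
\]
Let $U_L=\log|\cdot|*\Theta_L'$. For a constant $c_L\lesssim1$, the function $U_L-U-c_L$ is negligible in $C^2$ on $|y|\leq L^{1/2}$. From now on we use the shifted coordinates
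\[
z=z_*(t)+rE(t)\Big(x+c_L\int_0^t\frac GX,\ y\Big),
\]
in which the affine part of the velocity of $\theta$ is $(gy-Gc_L/X,0)$.

\begin{lemma}\label{lem:cutoff}
On $\Omega$, the field $(gy-Gc_L/X,0)+R_t\theta_c$ differs from
\[
u^\flat=\Big(gy+\frac GX(\chi_1U_L-c_L),0\Big)+R_tw
\]
by an error which is negligible in $L^2\cap C^1$. Moreover $\partial_t\theta_c+u^\flat\cdot\nabla\theta_c$ is negligible in $L^2$, and $\partial_ts+u^\flat\cdot\nabla s$ is negligible in $C^1(\Omega\cap\{|s|\leq3/2\})$.
\end{lemma}
\begin{proof}
We use \eqref{eq:Rt}, the expansion of $K_0$ and $\int\Theta_L'=0$. For $|y|\leq3L$ they bound the Fourier transform of $R_t(\chi_1\Theta_L)-(\chi_1U_L/X,0)$, and of its $y$-derivatives, by
\[
O\big(G^CL|k|(1+|\log|k||)|\hat\chi_1(k)|\big).
\]
Since $\|\chi_1'\|_{L^2}\leq CL^{-5}$, this difference is $O(G^CL^{-3})$ in $H^3(\R\times[-3L,3L])$.

The commutator $[R_t,\chi_1]$ has kernel at most $G^C|z|^{-2}\min\{1,|z|L^{-10}\}$, whose $L^{5/3}$ norm is $O(G^CL^{-8})$. The same holds with $\chi_1'$ in place of $\chi_1$. Hence $[R_t,\chi_1]w=O(G^CL^{-8})$ in $C^1$. As $|\Omega|\leq CL^{12}$, it is also negligible in $L^2(\Omega)$. Finally, $(1-\chi_1)R_tw$ is negligible on $\Omega$ by the choice of the strip. This proves the first claim.

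On $|y|\leq L^{1/2}$, which contains $\supp w$, the field $u^\flat$ differs from the velocity in \eqref{eq:model} by $((\chi_1-1)GU_L/X,0)$ and a term which is negligible in $C^1$. The former multiplies $w_x$ or $s_x$, and these are negligible on the part of $\Omega$ where $\chi_1\neq1$. It remains to consider the terms where a derivative falls on a cutoff. In $L^2$, they are $O(G^CL^{3/2}\|\chi_1'\|_{L^2})$ and $O(GL^{-1}\|R_tw\|_{L^2})$.
\end{proof}

\subsection{The exact solution}
We rescale $\theta$ to $r^{-1}\theta(t,rz)$. This preserves the equation, the inequality in (A2), and the sizes of $\nabla\theta$, $\nabla u$, $\nabla\Xi$ and $\|\nabla^2\theta\|_{L^2}$. It decreases higher derivatives and $\nabla\mu$. The change of variables to $(x,y)$ now preserves area and distorts lengths by at most $G^C$.

The set $\Omega'=\{|z-z_*|\geq1/(rS)\}$ contains $\supp\nabla\theta$ and $\{\mu\neq1\}$. Since $r=L^{-100}$, the following are negligible:
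\begin{itemize}
\item the non-affine part of $R\theta$, in $L^2\cap C^1(\Omega)$;
\item the field $R\theta_c$, in $L^2\cap C^1$ of a unit neighbourhood of $\Omega'$;
\item the Hilbert--Schmidt norm of $1_\Omega R1_{\Omega'}$.
\end{itemize}
By Lemma \ref{lem:cutoff}, $\theta+\theta_c$ therefore solves SQG up to a residual $\mathcal E$ with $\|\mathcal E\|_{L^2}\lesssim G^CL^{-c_0}$. Here $c_0>0$ does not depend on $N$.

Let $\theta^+$ be the smooth solution with datum $(\theta+\theta_c)(0)$, and let $d=\theta^+-\theta-\theta_c$. We work on the maximal interval on which
\begin{equation}\label{eq:boot}
\|d\|_{H^5}\leq L^{-c_0/4},
\end{equation}
and show that this interval is $[0,T]$.

\emph{Step 1: the velocity.} We use the standard logarithmic inequality in the form $\|R^if\|_{L^\infty}\lesssim\|f\|_{L^\infty}+G^{-100}$, valid when $\|f\|_{H^2}\leq L^C$. It shows that $\nabla\theta^+$ and $\nabla R\theta^+$ are $O(G^C)$ in $C^1$.

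Let $(u_1,u_2)$ be the velocity of $\theta^+$ in the coordinates $(x,y)$, and $D_t$ its material derivative. On $\Omega$ it equals $u^\flat$, up to an error which is negligible in $C^1$. Thus on $\Omega\cap\{|s|\leq3/2\}$,
\begin{equation}\label{eq:sheet}
D_ts\ \text{ is negligible in }C^1,\qquad|\partial_xu_1|+|\partial_yu_1||\zeta_x|\leq1 .
\end{equation}
The second bound follows from Proposition \ref{prop:core} b), because the logarithmic inequality gives $|\partial_xu_1|\lesssim(G\sup|\zeta_x|+G^{-99})/X$, up to a negligible term, and $|\partial_yu_1|\lesssim\Gamma$.

\emph{Step 2: the flow.} We claim that $|\nabla\Xi_t^+|\lesssim G^C$ on $\supp\nabla\theta^+(0)$. There are four kinds of particles.

(1) Consider a particle from $\supp\nabla\theta(0)$. Near its old trajectory, the velocity has changed negligibly in $C^1$. The old linearised flow between any two times is at most $S^2$. By Duhamel's formula and a continuity argument, the trajectory and its derivative change negligibly.

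(2) For a particle in the front, use the coordinates $(x,s)$. By \eqref{eq:sheet}, it keeps its label $s$ up to a negligible error. The linearised equation has bounded diagonal entries, an upper right entry $O(G^C)$ and a negligible lower left entry. Lemma \ref{lem:ode} applies.

(3) For a particle in $\supp\vt$, use Proposition \ref{prop:core} c). Its height changes by $O(1)$. Choose $t_3\in(t_b,t_2)$ with $X(t_3)=G^{50}$. On $[t_1,t_3]$ we have $|\partial_yu_1|\lesssim G^{-85}$ and $|\partial_xu_2|\lesssim1$. On the other two intervals $|\partial_yu_1|\lesssim G^8$ and $|\partial_xu_2|\lesssim G^{-35}$. Apply Lemma \ref{lem:ode} three times.

(4) The remaining particles start at $y\leq1$, either in $\supp\chi_1'$ or in $L\leq-y\leq2L$. They travel at most $G^CL$ horizontally. Along their paths $u_2$ and $\partial_xu$ are negligible, and Lemma \ref{lem:ode} applies again.

\emph{Step 3: the weight.} Define
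\[
\varpi=\chi_1G\Theta'(s)s_y\geq0,\qquad\delta=G^{-210},\qquad\mu_c=\frac\delta{\delta+\varpi},\qquad\mu^+=\mu\mu_c .
\]
Write $\|f\|_c^2=\int\mu_cf^2$, so that $\|f\|_{L^2}\lesssim(G/\delta)^{1/2}\|f\|_c$. Since $s_x=-\zeta_xs_y$, we have $D_ts_y=(\partial_xu_1+\partial_yu_1\zeta_x)s_y$ up to a negligible term. Hence $|D_t\mu_c|\leq\mu_c$ by \eqref{eq:sheet}.

Up to a negligible term in $L^\infty$, $\nabla\theta_c=\varpi(-\zeta_x,1)+\chi_1\nabla\vt$. We estimate the three corresponding parts of $\int\mu_cf\,R_tf\cdot\nabla\theta_c$. For the main one we use $\mu_c\varpi=\delta(1-\mu_c)$ and $\int fR^2f=0$:
\[
\Big|\int\mu_c\varpi f\,XR^2f\Big|=\delta X\Big|\int\mu_cf\,R^2f\Big|\lesssim X(\delta G)^{1/2}\|f\|_c^2\lesssim G^{-3}\|f\|_c^2 .
\]
Next, $\mu_c^{1/2}\varpi\lesssim(\delta G)^{1/2}$ gives
\[
\Big|\int\mu_c\varpi\zeta_xf\,X^{-1}R^1f\Big|\lesssim\frac GX\sup|\zeta_x|\,\|f\|_c^2\lesssim G^{-0.2}\|f\|_c^2 .
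\]
For the last part, $X^{-1}|\vt_x|+X|\vt_y|\lesssim G^{-85}$, and $\mu_c=1$ outside $|y|\leq2$. By \eqref{eq:K0}, for each $k$ the kernels of $R^1,R^2$ are at most $C/|y-y'|$. Their norms from $L^2(|y|\leq2)$ to $L^2(|y|\geq G^{90})$ are thus at most $CG^{-45}$. This part is therefore
\[
\lesssim G^{-85}\big(1+G^{-45}(G/\delta)^{1/2}\big)\|f\|_c^2\lesssim G^{-24}\|f\|_c^2 .
\]

Now let $\cQ^+$ be the form in (A2) for $(\theta^+,\mu^+)$. Up to negligible multiples of $\|f\|_{L^2}^2$, the value $\cQ^+(f)$ is the sum of $\cQ(f1_{\Omega^c})$ and of the terms just estimated, evaluated on $f1_{(\Omega')^c}$. Consequently
\begin{equation}\label{eq:Qplus}
\cQ^+(f)\leq(\log S+3)\int\mu^+f^2 .
\end{equation}

\emph{Step 4: conclusion.} The difference $d$ solves
\[
\partial_td+R\theta^+\cdot\nabla d+Rd\cdot\nabla\theta^+=Rd\cdot\nabla d-\mathcal E,\qquad d(0)=0 .
\]
Test this with $\mu^+d$. By \eqref{eq:boot}, \eqref{eq:Qplus} and Gr\"onwall's lemma, $\|d\|_{L^2}\lesssim G^CL^{-c_0}$.

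On the other hand $\|\nabla^2(\theta+\theta_c)\|_{H^{N-2}}\lesssim G^CL^6$. By Steps 1 and 2 and Lemma \ref{lem:tame}, the same bound holds for $\theta^+$. Choose $N$ with $5(6+c_0)/N\leq c_0/2$. Interpolation gives $\|d\|_{H^5}\lesssim G^CL^{-c_0/2}$, which improves \eqref{eq:boot} when $M$ is large.

So $\theta^+$ exists on $[0,T]$, and it depends continuously on $V$ in $H^5$. Undoing the rescaling, (A1) and (A2) hold with $G^{C_*}$ in place of $S$, where $C_*$ depends only on $N$ and $M$.

In the original variables $\theta^+-\theta=r(\theta_c+d)$. This gives the first bound in Theorem \ref{thm:step} ii) and the support property in iii). On $[0,t_0]$, (P1) and Proposition \ref{prop:core} b) give $X|\partial_y\theta_c|+X^{-1}|\partial_x\theta_c|\lesssim G^{-1}$, which is the second bound in ii). For iv), take the points $(x,y)=(0,\pm2)$.

\section{The new trajectory}\label{sec:particle}

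It remains to choose $V$ and to verify (A3) for $\theta^+$. In the region $|x|\leq L$, $2\leq y\leq2y_c$, the velocity $(u_1,u_2)$ equals $(\bar U,0)+R_tw$ up to a negligible error in $C^1$. It is therefore described by Proposition \ref{prop:core} d). In this section $o(1)$ refers to $G\to\infty$, uniformly in $V$ and $\theta$.

\subsection{Reduction to a pendulum}
We have $|\partial_k^j\Phi|\lesssim G$ for $j\geq2$, and $|k-1|\leq2G^{-0.6}$ on the support of $a$. So $\Phi$ is affine in $k$ up to $O(G^{-0.2})$. Put $\xi(t,x)=(x-\partial_k\Phi(t,1))/\ell$. Then \eqref{eq:psi1} gives, in $C^2$,
\begin{equation}\label{eq:packet}
\psi_1=-\frac{2G\eta}Xh\,\Psi(\kappa,y)\Re\big[A(\xi)e^{i(x-\Phi(t,1))}\big]+O(G^{0.8}\eta).
\end{equation}
After removing the affine phase, the factor multiplying $\hat A$ in \eqref{eq:psi1} costs $O(G^{0.6})$ for each $k$-derivative. Its inverse transform therefore decays rapidly beyond the scale $G^{0.6}\ll\ell$. Hence
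\begin{equation}\label{eq:far}
|\nabla^2\psi_1|\lesssim G^{-10}\qquad\text{if }\operatorname{dist}(\xi,\supp A)\geq1 .
\end{equation}

Introduce the variables
\[
\tau=\sigma(t-t_*),\qquad\tilde x=x-\int_{t_*}^t\bar U(t',y_c)\dd t',\qquad\tilde y=\frac{GU'(y_c)}{X_0\sigma}(y-y_c).
\]
Consider $|\tau|+|\tilde x|\leq20\tau_-$ and bounded $\tilde y$. Since $X'(t_*)=0$, we have $X=X_0+O(\sigma^{-2})$ there. Using $U(y_c)=c(\kappa_0)$ and $\ell=G/\sigma$, we obtain
\[
x-\Phi(t,1)=\tilde x+O(G\sigma^{-3})=\tilde x+O(G^{-0.05}),\qquad\xi=\nu\tau+O(G^{-0.6}).
\]
Recall that $G^2\eta=\sigma^2$. By \eqref{eq:packet} and the definition of $A$, the particles of $\theta^+$ obey
\begin{equation}\label{eq:pend}
\frac{\mathrm d\tilde x}{\mathrm d\tau}=\tilde y+o(1),\qquad\frac{\mathrm d\tilde y}{\mathrm d\tau}=\Im\big(P(\tau)e^{i\tilde x}\big)+o(1),
\end{equation}
with errors small in $C^1$ with respect to $(\tilde x,\tilde y)$. By \eqref{eq:P}, the force is $\sin\tilde x$ on $[-\tau_--1,0]$ and $\sin(\tilde x-V\tau)$ on $[1/\log G,\tau_++1]$.

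\subsection{The tangency}
By Lemma \ref{lem:pend}, some horizontal segment at time $-\tau_-$ is mapped at time $0$ onto a graph
\[
\tilde y=2\sin(\tilde x/2)+o(1),\qquad1\leq\tilde x\leq2\pi-1 .
\]
Apply the same lemma in the variables $(-\tau,\tilde x-V\tau,V-\tilde y)$. It shows that some horizontal segment at time $\tau_+$ comes from a graph $\tilde y=V-2\sin(\tilde x/2)+o(1)$ over the same interval.

The gap between the graphs is $V-4\sin(\tilde x/2)+o(1)$. It depends continuously on $V\in[3,5]$ and is positive at both endpoints. Its minimum is negative for $V=3$ and positive for $V=5$. \emph{We fix $V$ so that the minimum is zero.} The two $C^1$ graphs are then tangent at an interior point.

Let $z_*^+$ be the trajectory through this point, and transport the common tangent vector by the linearised flow. This vector is horizontal both at $\tau=-\tau_-$ and at $\tau=\tau_+$.

\subsection{The trajectory at earlier times}
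We claim that along $z_*^+$ the linearised flow is $O(G^C)$ between any two times before $\tau=-\tau_-$. Since $|u_2|\lesssim G^{-0.3}$, the particle stays at $y=y_c+O(G^{-0.3})$ and $|x|\leq G^C$. Along it $|\partial_xu_1|\leq1$.

On $[0,t_1]$ we have $|\partial_yu_1|\lesssim G^9$ and $|\partial_xu_2|\lesssim G^{-30}$, so Lemma \ref{lem:ode} applies. Let $t_4$ correspond to $\tau=-\tau_--2-2/\nu$. Between $t_4$ and $\tau=-\tau_-$, the claim follows from \eqref{eq:pend}.

On $[t_1,t_4]$ we have $|\partial_yu_1|\lesssim G$. By Lemma \ref{lem:ode} and Proposition \ref{prop:core} d), it is enough to show that the integral of $\partial_x^2\psi_1$ along the trajectory is $O(G^{-1.2})$ on every subinterval.

\emph{On $[t_1,t_2]$ the wave is not resonant.} By (P3) and Lemma \ref{lem:mode}, $c(\kappa k)-U(y(t))\geq0.05$. In \eqref{eq:psi1}, integrate by parts in time with the phase $k\int\bar U(t,y(t))\dd t-\Phi(t,k)$, whose derivative is
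\[
\frac{kG}X\Big(U(y)-c(\kappa k)+\frac{gXy}G\Big).
\]
The factor $G/X$ cancels the one in \eqref{eq:psi1}. The remaining amplitude, including $\exp(ik\int(u_1-\bar U)\dd t)$, is $O(|a|)$ together with its time derivative. The integral is therefore $O(\eta)$.

\emph{On $[t_2,t_4]$ the wave has not arrived.} Along the trajectory,
\[
\ell\,\frac{\mathrm d\xi}{\mathrm dt}=\frac GX\big(U(y_c)-c(\kappa)-\kappa c'(\kappa)+o(1)\big)>0,
\]
because $1-2\log1.2>1/2$. At time $t_4$, the value of $\xi$ lies to the left of $\supp A$ at distance at least $2+o(1)$. So \eqref{eq:far} applies on the whole interval. This proves the claim.

\begin{proof}[End of the proof of Theorem \ref{thm:step}]
Let $X^+(t)$ be the length, in the original variables, of the vector chosen above. Up to a common normalisation, it agrees with the length in the variables $(\tilde x,\tilde y)$ within a factor $G$.

Let $t_0^+,t_b^+,t_2^+,T^+$ correspond to $\tau=-\tau_-,\ 0,\ \tau_+-\frac12,\ \tau_++\frac12$. By Lemma \ref{lem:pend}, $X^+$ is a multiple of $\cosh(\tau-\tau_+)+o(1)$ when $\tau-\tau_+$ stays bounded. It therefore has an interior minimum $t_*^+$ on $[t_2^+,T^+]$, at $\tau=\tau_++o(1)$. Normalise the vector so that $X^+(t_*^+)=X_0$.

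By the same lemma, $\log X^+$ increases by $(103\pm0.2)\log G^b$ on $[t_0^+,t_b^+]$, and decreases by $(100\pm0.2)\log G^b$ on $[t_b^+,t_*^+]$. On each of these intervals $X^+$ is monotone up to a factor $G^C$. On $[0,t_0^+]$ it is constant up to such a factor. For large $C_*$ and then large $b$, this gives (P1) and (P2) with parameters $(G^{C_*},G^b)$; the time $t_1^+$ exists by continuity.

Since $1.05<\cosh\frac12<1.2$, (P3) holds for bounded $\tau_+-\tau$. For large $\tau_+-\tau$ it follows from parts a) and b) of Lemma \ref{lem:pend}.

The particle stays at $y=y_c+o(1)$. By Steps 2 and 3 of Section \ref{sec:glue}, its distance from $\supp\nabla\theta^+\cup\{\mu^+\neq1\}$ is at least $rG^{-C}\geq G^{-C_*}$. This proves (A3). It also starts in $\Omega$, which completes iii). Finally, i) holds because $\tau_\pm/\sigma\lesssim G^{-0.35}$.
\end{proof}

\appendix
\section{Some useful lemmas}\label{app}

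\begin{lemma}\label{lem:tame}
Let $\theta$ be a smooth compactly supported solution on $[0,T]$, $T\leq1$. Suppose that $\|\nabla\theta\|_{C^1}+\|\nabla u\|_{C^1}\leq K$ and that $|\nabla\Xi_t|\leq K$ on $\supp\nabla\theta(0)$, where $K\geq2$. Then for $n\geq3$,
\[
\sup_t\|\nabla^n\theta\|_{L^2}\leq K^{C_n}\big(\|\nabla^n\theta(0)\|_{L^2}+\sup_t\|\nabla^{n-1}\theta\|_{L^2}\big).
\]
\end{lemma}
\begin{proof}
Let $F=\nabla\Xi_t\circ\Xi_t^{-1}$. On $\supp\nabla\theta(t)$, Duhamel's formula for $\nabla^2\Xi_t$ gives $|F|+|F^{-1}|+|\nabla F|\leq K^C$. Put $Z=\nabla^n\theta$ and $\tilde Z=Z(F\cdot,\dots,F\cdot)$. In the equation for $\tilde Z$, the terms containing $\nabla u$ cancel.

The products $\nabla^ju\,\nabla^{n+1-j}\theta$ with $2\leq j\leq n-1$ are at most $CK\|\nabla^{n-1}\theta\|_{L^2}$ in $L^2$, by the Gagliardo--Nirenberg inequalities.

The remaining term $\nabla^nu\cdot\nabla\theta$ contributes $-\sum_i\int Z\cdot M_iR_iZ$ to $\frac12\frac{\mathrm d}{\mathrm dt}\|\tilde Z\|_{L^2}^2$. Here $R_i$ are the components of $R$, and $M_i=\partial_i\theta\,(FF^T)^{\otimes n}$ is symmetric with $\|\nabla M_i\|_{L^\infty}\leq K^{C_n}$. Since $R_i$ is skew-adjoint, each integral equals $\frac12\int Z\cdot[M_i,R_i]Z$. Now use Calder\'on's estimate \cite{Cal},
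\[
\|[M,R_i]\nabla f\|_{L^2}\leq C\|\nabla M\|_{L^\infty}\|f\|_{L^2}.
\]
We obtain $\frac{\mathrm d}{\mathrm dt}\|\tilde Z\|_{L^2}\leq K^{C_n}\|\nabla^{n-1}\theta\|_{L^2}$, and the claim follows by integration.
\end{proof}

\begin{lemma}\label{lem:ode}
Consider $v_1'=a_1v_1+pv_2$, $v_2'=Q'v_1+a_2v_2$ on an interval of length at most $1$. If $|a_1|,|a_2|\leq2$, $|p|\leq B$ and $|Q|\leq1/B$, then the fundamental matrix is bounded by $C(B+1/B)$.
\end{lemma}
\begin{proof}
The pair $(v_1,B(v_2-Qv_1))$ solves a linear system whose coefficients are bounded by an absolute constant.
\end{proof}

The last lemma is a non-autonomous form of the classical inclination lemma.

\begin{lemma}\label{lem:pend}
Let $\tau_n\to\infty$ and $0\leq\epsilon_n\to0$. Consider vector fields on $[-\tau_n-1,0]\times[-7,7]^2$ which are uniformly bounded in $C^1_{x,y}$, and which converge to $(y,\sin x)$ in $C^1_{x,y}$ uniformly for $\tau\leq-\epsilon_n$. For large $n$, some segment of $\{y=0\}$ at time $-\tau_n$ is mapped at time $0$ onto a $C^1$ graph over $[1,2\pi-1]$. This graph depends continuously on the field and converges to $y=2\sin(x/2)$. Uniformly along these trajectories, the image $v$ of the vector $(1,0)$ satisfies:
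\begin{itemize}
\item[a)] $\big|\log(|v(\tau')|/|v(\tau)|)-(\tau'-\tau)\big|\leq10^{-3}|\tau'-\tau|+C$;
\item[b)] $|v_1|\geq|v|/4$ on $[-\tau_n+1,-C]$;
\item[c)] $v_1(\tau-\tau_n)\to\cosh\tau$, locally uniformly on $[-1,\infty)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $p=x+y$, $q=x-y$ and $Q=\{|p|,|q|\leq10^{-3}\}$. On $Q$ the field is close in $C^1$ to $(p,-q)$, so trajectories can leave $Q$ only through the sides $|p|=10^{-3}$. The cone $|v_q|\leq v_p$ is invariant, and after unit time it is mapped into $|v_q|\leq v_p/2$. Inside it, $v_p$ grows at the rate $1\pm10^{-3}$.

Fix $\tau_0$ so large that the point with $p=10^{-3}$ on the separatrix $y=2\sin(x/2)$ passes $x=2\pi-1/2$ within time $\tau_0$. Consider the points of $Q\cap\{y=0\}$ which remain in $Q$ from time $-\tau_n$ to time $-\tau_0$. By the cone property they form a segment, whose image crosses $Q$ from side to side. This gives a) and b).

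As $n\to\infty$, any limit of these trajectories solves the pendulum equation and stays in $Q$ for all $\tau\leq-\tau_0$. It therefore lies on the unstable manifold of the origin. Any limit of the normalised tangent vectors stays in the cone for all $\tau\leq-\tau_0$, so it is tangent to that manifold. Hence the image at time $0$ converges in $C^1$ to an arc of the separatrix, and it is a graph over $[1,2\pi-1]$. Continuous dependence follows from that of the flow.

Finally, a limit of the trajectories shifted by $\tau_n$ starts on $\{y=0\}$ and stays in $Q$ forever. It is thus the equilibrium, and c) follows.
\end{proof}

\end{document}
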